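# Join–meet positivity in the equivariant K-theory of minuscule varieties, and cell transfer for Schur Q-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo, Kang, Liu and Xiong proved the Thomas–Yong join–meet inequality in the ordinary K-theory of Grassmannians. We prove it in torus-equivariant K-theory, and for every minuscule variety. We show that every inequality between two quadratic Plücker monomials that holds on the totally nonnegative part lifts in the same way. We also prove the Lam–Pylyavskyy cell transfer conjecture for skew Schur Q-functions.

## 1. Introduction

### Previous results

Write $\lambda\vee\mu$ and $\lambda\wedge\mu$ for the union and intersection of two diagrams. Lam, Postnikov and Pylyavskyy [LPP] proved that $s_{\lambda\vee\mu}s_{\lambda\wedge\mu}-s_\lambda s_\mu$ is Schur positive, and likewise for skew shapes. Speyer [Sp] extended the straight-shape inequality to a larger family of pairs of partitions.

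Thomas and Yong [TY, Conjecture 9.2] conjectured an analogue for stable Grothendieck polynomials, and also raised the minuscule case. Signed Schur positivity of the Grothendieck difference was proved in [CCPS] and refined in [GKL]. Guo, Kang, Liu and Xiong [GKLX] then proved the conjecture:

$$G_{\lambda\vee\mu}G_{\lambda\wedge\mu}-G_\lambda G_\mu\in\sum_\nu \mathbb N\,(-1)^{|\nu|-|\lambda|-|\mu|}G_\nu.\tag{1}$$

All these results are non-equivariant and of type A. Guo, Kang and Liu [GKL, §1.3] conjectured an equivariant version for double Schur polynomials, and suggested one for double Grothendieck polynomials. Lam and Pylyavskyy [LP, §5] conjectured a version for skew Schur Q-functions. To my knowledge these statements and the minuscule case were open.

### New results

We work over $\mathbb C$. Let $G$ be a simple, adjoint, simply laced group. Fix opposite Borel subgroups $B,B^-$, the torus $T=B\cap B^-$, and the simple roots $\alpha_1,\dots,\alpha_r$. Let $X=G/P$ be minuscule. Thus $X$ is a Grassmannian, a maximal orthogonal Grassmannian, an even quadric, the Cayley plane or the Freudenthal variety. The minuscule varieties of types B and C are isomorphic to varieties in this list, and Theorem A follows for them by restricting the torus.

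The Schubert varieties of $X$ are indexed by *shapes* $\lambda$, which are the order ideals in a finite poset $\Pi$ of *boxes* [St]. Join and meet are union and intersection. Each box has a colour $i\in\{1,\dots,r\}$, and adding a box of colour $i$ multiplies the minimal coset representative $w_\lambda$ on the left by $s_i$.

The variety $X_\lambda=\overline{Bw_\lambda P/P}$ has dimension $|\lambda|$, and $X^\lambda=\overline{B^-w_\lambda P/P}$ has codimension $|\lambda|$. Put $\mathcal O^\lambda=[\mathcal O_{X^\lambda}]\in K_T(X)$ and write

$$\mathcal O^\lambda\mathcal O^\mu=\sum_\nu(-1)^{|\nu|-|\lambda|-|\mu|}\,k^\nu_{\lambda,\mu}\,\mathcal O^\nu,\qquad z_i=e^{-\alpha_i}-1.$$

Anderson, Griffeth and Miller [AGM] proved that $k^\nu_{\lambda,\mu}\in\mathbb N[z_1,\dots,z_r]$.

**Theorem A.** *For every minuscule $X$ and all shapes $\lambda,\mu,\nu$,*

$$k^\nu_{\lambda\vee\mu,\lambda\wedge\mu}-k^\nu_{\lambda,\mu}\in\mathbb N[z_1,\dots,z_r].$$

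For Grassmannians, setting $z=0$ gives (1). The terms of degree $|\lambda|+|\mu|-|\nu|$ in $z$ give the inequality in equivariant cohomology, which is the double Schur conjecture of [GKL]. For example, on $\mathrm{Gr}(2,4)$,

$$\mathcal O^{(2,1)}\mathcal O^{(1)}-\mathcal O^{(2)}\mathcal O^{(1,1)}=(1+z_1)(1+z_2)(1+z_3)\,\mathcal O^{(2,2)}.$$

The proof also applies to other pairs of shapes. Let $V$ be the vector space with basis $v_\lambda$. Let $e_i$ act on it by adding a box of colour $i$, or by zero if this is impossible. Let $\mathsf U_{\ge0}$ be the monoid generated by the $\exp(ce_i)$ with $c\ge0$, and let $p_\lambda(g)$ be the coefficient of $v_\Pi$ in $gv_\lambda$. For Grassmannians, the $p_\lambda$ are the Plücker coordinates on a dense subset of the totally nonnegative Grassmannian.

**Theorem B.** *If $p_\lambda p_\mu\le p_{\lambda'}p_{\mu'}$ on $\mathsf U_{\ge0}$, then $|\lambda|+|\mu|=|\lambda'|+|\mu'|$, and $k^\nu_{\lambda',\mu'}-k^\nu_{\lambda,\mu}\in\mathbb N[z_1,\dots,z_r]$ for all $\nu$.*

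In type A, the Schur-positive counterpart of Theorem B is due to Rhoades and Skandera [RS]. Our last result is the Lam–Pylyavskyy conjecture.

**Theorem C.** *For all shifted skew shapes $\lambda/\mu$ and $\nu/\rho$, the difference*

$$Q_{(\lambda\vee\nu)/(\mu\vee\rho)}\,Q_{(\lambda\wedge\nu)/(\mu\wedge\rho)}-Q_{\lambda/\mu}\,Q_{\nu/\rho}$$

*is a nonnegative combination of Schur Q-functions.*

We do not treat the K-theory of Lagrangian Grassmannians, which are not minuscule, or skew shapes in K-theory.

### Method

From [GKLX] we take the strategy of degenerating $X^\lambda\times X^\mu$, comparing special fibres by geometric Satake, and applying a vanishing theorem. Our main change is to use only an open part of their degeneration, namely the deformation of $X\times X$ to the tangent bundle $TX$. A group scheme acts transitively on its fibres. This simplifies the study of singularities and lets us use the mixing-space method of [AGM]. A short type-free induction replaces the Temperley–Lieb combinatorics. Skew shapes are reached by a positive operator on limit cycles.

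## 2. The degeneration and its singularities

Put $R_s=\mathbb C[t]/(t(t-s))$. For a smooth quasi-projective variety $Y$, let $\mathrm JY\to\mathbb A^1$ be the Weil restriction whose fibre over $s$ is $Y(R_s)$. It is smooth over $\mathbb A^1$. Evaluation at $t=0$ and $t=s$ identifies its part over $\mathbb G_m$ with $\mathbb G_m\times Y\times Y$, and its fibre over $0$ is $TY$. The functor $\mathrm J$ preserves products and open immersions. The group scheme $\mathrm JG$ acts on $\mathcal X=\mathrm JX$, transitively on each fibre.

For an irreducible closed $Z\subset X\times X$, let $\mathcal Z$ be the closure of $\mathbb G_m\times Z$ in $\mathcal X$. It is flat over $\mathbb A^1$. When $Z=X^\lambda\times X^\mu$, denote this closure by $\mathcal Y_{\lambda,\mu}$. It is stable under $\mathrm JB^-$, because this holds over $\mathbb G_m$.

The scheme-theoretic special fibre $C_{\lambda,\mu}\subset TX$ of $\mathcal Y_{\lambda,\mu}$ is the normal cone to $X^\lambda\cap X^\mu$ in $X^\lambda\times X^\mu$. It has pure codimension $|\lambda|+|\mu|$, and

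$$[\mathcal O_{C_{\lambda,\mu}}]\in K_T(TX)\ \text{ is the pullback of }\ \mathcal O^\lambda\mathcal O^\mu.\tag{2}$$

To see this, pull back $[\mathcal O_{\mathcal Y_{\lambda,\mu}}]$ along the inclusion $\mathbb A^1\times X\to\mathcal X$ of constant maps. This inclusion is the diagonal at $s=1$ and the zero section at $s=0$. Homotopy invariance gives (2).

We use two results of Achinger and Perrin [AP, Theorem 1 and statement (b) of the introduction]. Let $Z\subset X\times X$ be irreducible, closed and stable under the diagonal action of $B$.

* **(AP1)** $Z$ is normal with rational singularities.
* **(AP2)** If $P_i\supset B$ is a minimal parabolic subgroup and $P_iZ\ne Z$, then $P_i\times^BZ\to P_iZ$ is birational.

**Proposition 1.** *For every such $Z$, the variety $\mathcal Z$ is normal with rational singularities. By conjugation, so is $\mathcal Y_{\lambda,\mu}$. In particular, $C_{\lambda,\mu}$ is Cohen–Macaulay.*

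*Proof.* We use descending induction on $\dim Z$. The first step follows Brion [B1].

Take a $B$-equivariant resolution $g:\widetilde{\mathcal Z}\to\mathcal Z$. Put $\mathcal F^0=g_*\mathcal O/\mathcal O_{\mathcal Z}$ and $\mathcal F^j=R^jg_*\mathcal O$ for $j>0$. The union $\mathcal N$ of their supports is the locus where $\mathcal Z$ fails to be normal with rational singularities. By (AP1), $\mathcal N\subset TX$.

*Step 1: $\mathcal N$ is stable under each $P_i$.* This is clear if $P_iZ=Z$, so assume otherwise. Let

$$\pi:P_i\times^B\mathcal X\cong\mathbb P^1\times\mathcal X\to\mathcal X$$

be the action map. For a $B$-equivariant sheaf $\mathcal F$ on $\mathcal X$, let $\mathcal F'$ be the induced sheaf on $P_i\times^B\mathcal X$.

By (AP2), $P_i\times^B\widetilde{\mathcal Z}$ is a resolution of $P_i\mathcal Z$. The latter is normal with rational singularities by induction. Since $R^{\ge2}\pi_*=0$, the Leray spectral sequence degenerates and gives

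$$\pi_*(\mathcal F^j)'=0\quad(j>0),\qquad \pi_*(g_*\mathcal O)'=\mathcal O_{P_i\mathcal Z}=\pi_*\mathcal O_{\mathcal Z}'.$$

Also $R^1\pi_*\mathcal O'_{\mathcal Z}=0$, because $\mathcal O'_{\mathcal Z}$ is a quotient of $\mathcal O_{\mathbb P^1\times\mathcal X}$. Hence $\pi_*(\mathcal F^0)'=0$ as well.

Suppose a component $\mathcal N_1$ of $\mathcal N$ is not $P_i$-stable. It is a component of the support of some $\mathcal F^j$. Let $\mathcal G\subset\mathcal F^j$ be the subsheaf of sections supported in $\mathcal N_1$. The support of $\mathcal G'$ is $P_i\times^B\mathcal N_1$, on which $\pi$ is generically finite. Therefore $0\ne\pi_*\mathcal G'\subset\pi_*(\mathcal F^j)'$, a contradiction.

*Step 2: $\mathcal N$ misses $TX|_A$, where $A\subset X$ is the open $B$-orbit.* The unipotent radical of $P$ is abelian. So $A$ is a vector space on which $B$ realizes all translations and dilations. If $Z$ misses $A\times A$, then $\mathcal Z$ misses $\mathrm JA$ and there is nothing to prove. Otherwise

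$$Z\cap(A\times A)=\{(x,y):y-x\in K\}$$

for a cone $K\subset A$, which is normal with rational singularities by (AP1).

For $s\ne0$, the point $x+tv$ of $\mathrm JA$ corresponds to $(x,x+sv)$. Since $K$ is a cone,

$$\mathcal Z\cap\mathrm JA=\{(s,x+tv):v\in K\}\cong\mathbb A^1\times A\times K.$$

This proves Step 2.

By Step 1, $\mathcal N$ is $G$-stable. By Step 2 it is therefore empty. ∎

## 3. Inclusion of normal cones

Let $\mathrm{Gr}$ be the affine Grassmannian of $G$. Let $\varpi$ be the minuscule coweight with $\mathrm{Gr}^\varpi\cong X$ as $G$-varieties. Under geometric Satake [MV], $V$ is the representation $V(\varpi)$ of the dual group, the $e_i$ are its Chevalley raising operators, and $v_\lambda$ is the class of the Mirković–Vilonen cycle $X^\lambda$.

Write $v_\lambda v_\mu$ for the image of $v_\lambda\otimes v_\mu$ in the Cartan component $V(2\varpi)$. Let $\overline{\mathcal X}$ be the closure of $\mathbb G_m\times X\times X$ in the Beilinson–Drinfeld Grassmannian for the two points $0,s$. We use three known facts.

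* **(S1)** The special fibre of $\overline{\mathcal X}$ is, as a scheme, the normal variety $\overline{\mathrm{Gr}^{2\varpi}}$ [Z, Proposition 3.1.14]. Hence $\overline{\mathcal X}$ is normal.
* **(S2)** The Mirković–Vilonen cycles $Z_b\subset\overline{\mathrm{Gr}^{2\varpi}}$ all meet $\mathrm{Gr}^{2\varpi}$, and give a weight basis $\mathcal B$ of $V(2\varpi)$ containing $v_\Pi^2$ [MV]. This basis is perfect [BKK, Theorem 5.2]. In particular, $e_i^{(a)}=e_i^a/a!$ maps $\{b\in\mathcal B:e_i^ab\ne0,\ e_i^{a+1}b=0\}$ injectively into $\mathcal B$.
* **(S3)** Write $[u:b]$ for the coefficient of $b$ in $u$. The closure of $\mathbb G_m\times X^\lambda\times X^\mu$ in $\overline{\mathcal X}$ has special fibre with fundamental cycle $\sum_b[v_\lambda v_\mu:b]\,[Z_b]$ [BKK, §7, Lemma 7.10].

**Lemma 2.** *The family $\mathcal X$ is the open subset of $\overline{\mathcal X}$ obtained by removing $\overline{\mathrm{Gr}^{2\varpi}}\setminus\mathrm{Gr}^{2\varpi}$.*

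*Proof.* Put $f=t(t-s)$. The group scheme of arcs, meaning $G$-valued functions on the formal neighbourhood of $\{f=0\}$, acts on $\overline{\mathcal X}$. An arc $g$ fixes the section $f^\varpi$ exactly when $f^{-\varpi}gf^\varpi$ is an arc. Since $\varpi$ pairs with every root to $0$ or $\pm1$, this says that $g\bmod f$ lies in $\mathrm JP'$, where $P'\subset G$ is the stabilizer of $t^\varpi\in X$.

The orbit map therefore gives an injective morphism $\mathcal X=\mathrm JG/\mathrm JP'\to\overline{\mathcal X}$. It is the identity over $\mathbb G_m$, and its image over $0$ is $\mathrm{Gr}^{2\varpi}$. By (S1) and Zariski's main theorem it is an open immersion. ∎

Say that $(\lambda',\mu')$ *dominates* $(\lambda,\mu)$ if either $(\lambda',\mu')=(\lambda\vee\mu,\lambda\wedge\mu)$, or the hypothesis of Theorem B holds.

In both cases $v_\lambda v_\mu$ and $v_{\lambda'}v_{\mu'}$ have the same weight, so $|\lambda|+|\mu|=|\lambda'|+|\mu'|$. This is clear in the first case. In the second, conjugation by the positive real torus preserves $\mathsf U_{\ge0}$ and scales each side of the inequality by a character. Since $p_\lambda p_\mu$ is positive somewhere, the two characters agree.

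**Lemma 3.** *For all $b\in\mathcal B$ we have $[v_\lambda v_\mu:b]\in\{0,1\}$. If $(\lambda',\mu')$ dominates $(\lambda,\mu)$, then $[v_\lambda v_\mu:b]\le[v_{\lambda'}v_{\mu'}:b]$.*

*Proof.* We use descending induction on the weight $\theta$ of $b$, and may assume that $v_\lambda v_\mu$ has weight $\theta$. The case $b=v_\Pi^2$ is trivial. Otherwise choose $i$ with $e_ib\ne0$.

Let $h_i$ be the corresponding Cartan generator. It acts on $v_\lambda$ by $-1$ if $\lambda$ has an addable box of colour $i$, and by $0$ or $1$ otherwise. So its eigenvalues on $V(2\varpi)$ lie in $[-2,2]$.

Put $a=2$ if $\theta(h_i)=-2$, and $a=1$ otherwise. By $\mathfrak{sl}_2$-theory, $e_i^{a+1}$ kills the weight space of $\theta$, and $e_i^ab\ne0$. By (S2), $e_i^{(a)}b\in\mathcal B$ and

$$[u:b]=[e_i^{(a)}u:e_i^{(a)}b]\qquad\text{for all $u$ of weight }\theta.\tag{3}$$

If neither $\lambda$ nor $\mu$ has an addable box of colour $i$, then (3) gives $[v_\lambda v_\mu:b]=0$. Otherwise exactly $a$ of the two shapes have one. Adding these boxes gives shapes $\lambda^+,\mu^+$ with $e_i^{(a)}(v_\lambda v_\mu)=v_{\lambda^+}v_{\mu^+}$. The first assertion follows by induction.

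For the join–meet inequality, only the second case needs an argument. Together, $\lambda^+\vee\mu^+$ and $\lambda^+\wedge\mu^+$ have exactly $a$ more boxes than $\lambda\vee\mu$ and $\lambda\wedge\mu$, all of colour $i$. Neither shape gains two boxes, since $e_i^2=0$ on $V$. Exactly $a$ of the shapes $\lambda\vee\mu,\lambda\wedge\mu$ can therefore be extended by a box of colour $i$, and

$$e_i^{(a)}(v_{\lambda\vee\mu}v_{\lambda\wedge\mu})=v_{\lambda^+\vee\mu^+}\,v_{\lambda^+\wedge\mu^+}.$$

Now apply (3) and induction.

Finally, call a weight vector $u$ *nonnegative* if $[gu:v_\Pi^2]\ge0$ for all $g\in\mathsf U_{\ge0}$. If $u$ is nonnegative of weight $\theta$, then so is

$$e_i^{(a)}u=\lim_{c\to\infty}c^{-a}\exp(ce_i)u.$$

By (3) and induction, nonnegative vectors have nonnegative coefficients. The hypothesis of Theorem B says that $v_{\lambda'}v_{\mu'}-v_\lambda v_\mu$ is nonnegative. ∎

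**Proposition 4.** *Every $C_{\lambda,\mu}$ is reduced. If $(\lambda',\mu')$ dominates $(\lambda,\mu)$, then $C_{\lambda,\mu}\subseteq C_{\lambda',\mu'}$ as schemes.*

*Proof.* By Lemma 2 and (S3), the fundamental cycle of $C_{\lambda,\mu}$ is

$$\sum_b[v_\lambda v_\mu:b]\,[Z_b\cap\mathrm{Gr}^{2\varpi}].$$

Lemma 3 gives generic reducedness and the inclusion of supports. Since $C_{\lambda,\mu}$ is Cohen–Macaulay, it is reduced. ∎

## 4. Proof of Theorems A and B

Let $(\lambda',\mu')$ dominate $(\lambda,\mu)$, and put $c=|\lambda|+|\mu|$. Fix a shape $\nu$ and a monomial $z^J=z_1^{j_1}\cdots z_r^{j_r}$. We express the coefficient $[z^J]k^\nu_{\lambda,\mu}$ as the dimension of a top cohomology group.

### Step 1: extracting the coefficient

Let $\phi:\Sigma\to X_\nu\subset X$ be a Bott–Samelson resolution for a reduced word of $w_\nu$. Its boundary $\partial\Sigma$ is a $B$-stable simple normal crossing divisor, and is the support of an effective ample divisor. We have $R\phi_*\mathcal O(-\partial\Sigma)=\mathcal O_{X_\nu}(-\partial X_\nu)$, and the classes of these sheaves form the basis dual to the $\mathcal O^\kappa$; see [B3, GK]. Thus

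$$\chi_T\bigl(\Sigma,\ \phi^*\mathcal O^\kappa\otimes\mathcal O(-\partial\Sigma)\bigr)=\delta_{\kappa\nu}.\tag{4}$$

Let $E=\prod_i(\mathbb C^{j_i+1}\setminus0)$, with $T$ acting on the $i$-th factor through $\alpha_i$. The action is free because $G$ is adjoint, and the quotient is $\mathbb P=\prod_i\mathbb P^{j_i}$. For a $T$-scheme $Y$, put $Y_{\mathbb P}=(E\times Y)/T$, and use the same subscript for induced K-classes.

The character $\alpha_i$ induces $\mathcal O(1)$ on the $i$-th factor. So $-z_i$ induces the structure sheaf of a hyperplane in that factor. Let $H\subset\mathbb P$ be the sum of one hyperplane from each factor with $j_i>0$. For every exponent vector $I$,

$$\chi\bigl(\mathbb P,\ (z^I)_{\mathbb P}\otimes\mathcal O(-H)\bigr)=(-1)^{|J|}\delta_{IJ}.$$

Put $S=\Sigma_{\mathbb P}$, $D=(\partial\Sigma)_{\mathbb P}+H$ and $d=\dim S-c=|J|+|\nu|-c$. Combining the last formula with (4) gives

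$$[z^J]k^\nu_{\lambda,\mu}=(-1)^d\,\chi\bigl(S,\ (\phi^*(\mathcal O^\lambda\mathcal O^\mu))_{\mathbb P}\otimes\mathcal O(-D)\bigr).\tag{5}$$

The divisor $D$ has simple normal crossings. It is the support of an effective ample divisor $D^+$: take the divisor induced by an effective ample divisor with support $\partial\Sigma$, and add a large multiple of $H$.

### Step 2: moving to general position

Let $U$ be the unipotent radical of $B$, with Lie algebra $\mathfrak n$. The bundle $\mathfrak n_{\mathbb P}$ is globally generated, since its weights are nonnegative sums of simple roots. Let $\Gamma$ be its space of sections, viewed as $T$-equivariant maps $\gamma:E\to\mathfrak n$. Define a morphism over $\mathbb A^1$ by

$$F:\Gamma\times\mathbb A^1\times S\to\mathcal X_{\mathbb P},\qquad(\gamma,s,[e,x])\mapsto\bigl[e,\ \exp(t\gamma(e))\,\phi(x)\bigr].$$

Let $\mathcal V$ be the scheme-theoretic preimage of $(\mathcal Y_{\lambda,\mu})_{\mathbb P}$.

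**Lemma 5.** *The scheme $\mathcal V$ is flat over $\mathbb A^1$, has rational singularities, and is empty or of pure codimension $c$. It has a projective resolution on which $D$ pulls back to a reduced simple normal crossing divisor.*

*Proof.* Consider the morphism

$$\Psi:\mathrm JB^-\times\Gamma\times E\times\Sigma\to\mathcal X,\qquad(b,\gamma,e,x)\mapsto b\exp(t\gamma(e))\,\phi(x).$$

We claim that $\Psi$ is smooth, and remains so when $E$ is replaced by a smooth subvariety and $\Sigma$ by a smooth $U$-stable subvariety.

It suffices to prove surjectivity of the differential for fixed $s$ and $e$. The evaluation $\Gamma\to\mathfrak n$ is surjective. Moving $x$ in its $U$-orbit, we reduce to the map

$$(\mathrm JB^-)_s\times\mathfrak n\times U\to\mathcal X_s,\qquad(b,\xi,u)\mapsto b\exp(t\xi)u\,\phi(x).$$

The map $(\xi,u)\mapsto\exp(t\xi)u$ is an isomorphism onto $(\mathrm JU)_s$, because $tR_s=\mathbb Ct$. Multiplication embeds $(\mathrm JB^-)_s\times(\mathrm JU)_s$ as an open subset of $(\mathrm JG)_s$. That group acts transitively on $\mathcal X_s$, which proves the claim.

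Let $q$ be the natural smooth surjection from the source of $\Psi$ to $\Gamma\times\mathbb A^1\times S$. Since $\mathcal Y_{\lambda,\mu}$ is $\mathrm JB^-$-stable,

$$q^{-1}\mathcal V=\Psi^{-1}\mathcal Y_{\lambda,\mu}.$$

The first assertion now follows from Proposition 1.

For the second, use resolutions functorial for smooth morphisms [K, Theorem 3.36], so that $q^*\widetilde{\mathcal V}=\Psi^*\widetilde{\mathcal Y}_{\lambda,\mu}$. By the claim, the preimage in this space of an intersection of $k$ components of $D$ is smooth over $\widetilde{\mathcal Y}_{\lambda,\mu}$, and is empty or of codimension $k$. Smoothness and codimension descend to $\widetilde{\mathcal V}$. ∎

Fix a general $\gamma\in\Gamma$. Let $\mathcal W\subset\mathbb A^1\times S$ be the fibre of $\mathcal V$ over $\gamma$, and let $W\subset S$ be the fibre of $\mathcal W$ over $s=0$. They have the following properties.

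* $\mathcal W$ has rational singularities [B2, Lemma 3].
* By generic smoothness, there is a projective resolution $g:\widetilde{\mathcal W}\to\mathcal W$ such that $g^*D$ is reduced with simple normal crossings.
* $\mathcal W$ is empty or of pure dimension $d+1$. The scheme $W$, being a general fibre of $\mathcal V|_{s=0}\to\Gamma$, is empty or of pure dimension $d$.

In particular, no component of $\mathcal W$ lies over $0$. After shrinking $\mathbb A^1$ around $0$, the projective morphism $\pi:\mathcal W\to\mathbb A^1$ is flat. Hence $W$ is Cohen–Macaulay.

The scheme $W$ is the preimage of the Cohen–Macaulay scheme $(C_{\lambda,\mu})_{\mathbb P}$ under a morphism of smooth varieties $S\to(TX)_{\mathbb P}$ lifting $\phi_{\mathbb P}$. It has the expected codimension, so the higher Tor sheaves vanish. By (2) and (5),

$$[z^J]k^\nu_{\lambda,\mu}=(-1)^d\chi\bigl(W,\mathcal O(-D)\bigr).\tag{6}$$

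If $d<0$, this coefficient is zero for both pairs of shapes. Assume from now on that $d\ge0$.

### Step 3: vanishing and comparison

For small rational $\varepsilon>0$, the divisor $\varepsilon g^*D^+$ is nef and big relative to $\pi g$. Its support has simple normal crossings, and its round-up is $g^*D$. Relative Kawamata–Viehweg vanishing [KMM, Theorem 1-2-3] gives

$$R^i(\pi g)_*\,\omega_{\widetilde{\mathcal W}}(g^*D)=0\qquad(i>0).$$

Since $\mathcal W$ has rational singularities, $Rg_*\omega_{\widetilde{\mathcal W}}=\omega_{\mathcal W}$. Therefore $R^i\pi_*\omega_{\mathcal W}(D)=0$ for $i>0$. The adjunction sequence

$$0\to\omega_{\mathcal W}(D)\xrightarrow{\,s\,}\omega_{\mathcal W}(D)\to\omega_W(D)\to0$$

then gives $H^i(W,\omega_W(D))=0$ for $i>0$. By Serre duality, $H^i(W,\mathcal O(-D))=0$ for $i\ne d$. So (6) becomes

$$[z^J]k^\nu_{\lambda,\mu}=\dim H^d\bigl(W,\mathcal O(-D)\bigr).$$

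Choose $\gamma$ general for both pairs of shapes, and let $W'$ be the corresponding scheme for $(\lambda',\mu')$. Proposition 4 gives $W\subseteq W'$. Since $\dim W'\le d$, the restriction map

$$H^d\bigl(W',\mathcal O(-D)\bigr)\to H^d\bigl(W,\mathcal O(-D)\bigr)$$

is surjective. Hence $[z^J]k^\nu_{\lambda',\mu'}\ge[z^J]k^\nu_{\lambda,\mu}$. This proves Theorems A and B. ∎

## 5. Proof of Theorem C

Choose $n\ge1$ at least as large as every part of $\lambda$ and $\nu$, and put $m=3n+1$. Let $X$ be one component of the variety of maximal isotropic subspaces of the quadratic space $\mathbb C^{2m}$. In this section $T$ is the maximal torus of $\mathrm{Spin}_{2m}$.

Shapes are now strict partitions with parts at most $3n$. We identify each with its set of parts. Let $c_k(M)$ be the number of parts of $M$ that are at least $k$. Containment of diagrams, written $M\le\Lambda$, means $c_k(M)\le c_k(\Lambda)$ for all $k$. Join and meet take the maximum and minimum of each $c_k$.

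The Richardson variety $X_{\Lambda/M}=X_\Lambda\cap X^M$ is irreducible of dimension $|\Lambda|-|M|$ if $M\le\Lambda$, and is empty otherwise. The spinor coordinates $\Delta_K$ form a basis of $H^0(X,\mathcal O(1))$, and $\Delta_K$ vanishes on $X_{\Lambda/M}$ unless $M\le K\le\Lambda$. The Chevalley formula states that

$$\operatorname{div}\bigl(\Delta_M|_{X_{\Lambda/M}}\bigr)=\sum_{M^+}[X_{\Lambda/M^+}],\tag{7}$$

where $M^+$ runs over the shapes obtained by adding one box to $M$.

### 5.1. Limit cycles and Q-functions

Extend the bilinear form $R_s$-linearly to $\mathbb C^{2m}\otimes R_s$, and take the coefficient of $t$. In the basis $1,\,t-s/2$ of $R_s$, the resulting form is

$$\bigl((a,b),(a',b')\bigr)\mapsto(a,b')+(b,a').$$

It is nondegenerate and independent of $s$.

A point of $\mathcal X_s$ is a free isotropic direct summand of $\mathbb C^{2m}\otimes R_s$ of rank $m$. Viewing it as a complex subspace gives an equivariant locally closed immersion

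$$\iota:\mathcal X\hookrightarrow\mathbb A^1\times\mathbb X,$$

where $\mathbb X$ is a component of the variety of maximal isotropic subspaces of $\mathbb C^{4m}$. Indeed, being $t$-stable is a closed condition, and being a free direct summand is then an open one.

For $s\ne0$, the map $\iota_s$ is a direct sum map. So the tautological bundle $\mathcal S$ pulls back to the direct sum of the two tautological bundles, and the spinor line bundle $\mathcal O(1)$ pulls back to $\mathcal O(1,1)$.

For an irreducible closed $Z\subset X\times X$, let $\operatorname{sp}(Z)$ be the fundamental cycle of the special fibre of the closure of $\iota(\mathbb G_m\times Z)$. Put $\operatorname{sp}(\varnothing)=0$. These cycles are supported on the locus $\mathbb Y\subset\mathbb X$ of $t$-stable subspaces of $\mathbb C^{2m}\otimes R_0$.

By Pragacz [P, §6], on any maximal orthogonal Grassmannian the ring map $Q_k\mapsto c_k(\mathcal S^\vee)$, with $c_k$ here the Chern class, sends the Schur P-function $P_\tau$ to the Schubert class of $\tau$. It sends $P_\tau$ to zero if $\tau$ does not fit.

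The ring of Q-functions is a self-dual Hopf algebra with $\langle P_\tau,Q_\kappa\rangle=\delta_{\tau\kappa}$ and $\langle P_\tau,Q_{\Lambda/M}\rangle=\langle P_\tau P_M,Q_\Lambda\rangle$ [M, III.5, III.8]. Its coproduct agrees with the Whitney sum formula. Intersection numbers are constant in flat families, so

$$\int_{\operatorname{sp}(X_{\Lambda/M}\times X_{\Lambda'/M'})}P_\tau(\mathcal S^\vee)=\langle P_\tau,\ Q_{\Lambda/M}Q_{\Lambda'/M'}\rangle.\tag{8}$$

By Kleiman transversality, Schubert classes pair nonnegatively with effective cycles. It therefore suffices to show that the appropriate difference of limit cycles is effective.

### 5.2. A positive operator on cycles

Choose a hyperbolic basis $y_j,y_j^*$ ($0\le j\le3n$) of $\mathbb C^{2m}$, with weights $\pm\epsilon_j$. Number it so that the coweight $\eta$ with $\langle\epsilon_j,\eta\rangle=j$ takes the value $1$ on every simple root.

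The *weight* of a $T$-fixed point of $X$ or $\mathbb X$ is the weight of its spinor line. This is half the sum of the weights in the corresponding subspace. Let $\operatorname{wt}M$ be the weight of the fixed point of $X$ indexed by $M$. For $j\ge1$, its $\epsilon_j$-coefficient is $-\frac12$ if $j\in M$, and $\frac12$ otherwise.

The *height* of a weight $\theta$ in the spinor space of $\mathbb X$ is the integer $\langle2\operatorname{wt}\varnothing-\theta,\eta\rangle$. Thus $\operatorname{wt}M+\operatorname{wt}M'$ has height $|M|+|M'|$.

**Lemma 6.** *The set $\mathbb Y$ has finitely many $\eta$-fixed points. They are $T$-fixed and have distinct weights.*

*Proof.* An $\eta$-fixed subspace is the sum of its $\eta$-eigenspaces. For $j\ge1$, these are $y_j\otimes I_j$ and $y_j^*\otimes\operatorname{Ann}I_j$ for an ideal $I_j\subset R_0$.

The zero eigenspace is a $t$-stable isotropic plane in $\langle y_0,y_0^*\rangle\otimes R_0$. If it contains $a+tb$ with $a\ne0$, then it also contains $ta$, and isotropy gives $(a,a)=(a,b)=0$. So it is $y_0\otimes R_0$ or $y_0^*\otimes R_0$. Otherwise it is $t\langle y_0,y_0^*\rangle$.

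The same description by an ideal therefore holds for $j=0$. The weight of the point is $\sum_j(\dim I_j-1)\epsilon_j$, which determines all the ideals. ∎

Let $Y\subset\mathbb Y$ be irreducible, closed and $T$-stable. Let $h_-(Y)$ and $h_+(Y)$ be the least and greatest heights in its linear span.

The height-$h_-(Y)$ part of a general point of $Y$ is a limit of that point under $\eta$. By Lemma 6 and irreducibility, it is a single fixed point $a(Y)\in Y$. So the height-$h_-(Y)$ part of the span is the line $a(Y)$. Projection to this line gives a nonzero section of $\mathcal O(1)|_Y$, unique up to a scalar. Let $\partial Y$ be its divisor, and extend $\partial$ linearly to $T$-stable cycles with rational coefficients. By construction, **$\partial$ preserves effectivity**.

Every component $Y'$ of $\partial Y$ satisfies $h_-(Y')>h_-(Y)$ and $h_+(Y')\le h_+(Y)$. Also $\partial Y\ne0$ if $\dim Y>0$. As in [MV], induction on dimension gives

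$$\dim Y\le h_+(Y)-h_-(Y).\tag{9}$$

**Lemma 7.** *Let $Z=X_{\Lambda/M}\times X_{\Lambda'/M'}$. For every component $Y$ of $\operatorname{sp}(Z)$, the point $a(Y)$ has weight $\operatorname{wt}M+\operatorname{wt}M'$. Moreover,*

$$\partial\operatorname{sp}(Z)=\sum_{M^+}\operatorname{sp}(X_{\Lambda/M^+}\times X_{\Lambda'/M'})+\sum_{M'^+}\operatorname{sp}(X_{\Lambda/M}\times X_{\Lambda'/M'^+}).$$

*Proof.* We may assume that $Z$ is nonempty. For $s\ne0$, the span of $\iota_s(Z)$ has only weights $\operatorname{wt}K+\operatorname{wt}K'$ with $M\le K\le\Lambda$ and $M'\le K'\le\Lambda'$. The same then holds for $Y$. Since $\dim Y=|\Lambda|+|\Lambda'|-|M|-|M'|$, inequality (9) forces $h_-(Y)=|M|+|M'|$. This proves the first assertion.

By Lemma 6, all components have the same point $a(Y)$. Choose a linear form $\sigma$ that is nonzero at this point and vanishes on all weight spaces of other weights. On each component $Y$, it cuts out $\partial Y$. For $s\ne0$ near $0$, its pullback to $Z$ is a nonzero multiple of $\Delta_M\otimes\Delta_{M'}$.

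On the closure of $\iota(\mathbb G_m\times Z)$, the Cartier divisors $\{s=0\}$ and $\{\sigma=0\}$ have no common component. Intersecting them in either order gives the same cycle [F, Theorem 2.4]. By (7), the two orders give the two sides of the formula. ∎

### 5.3. From straight shapes to skew shapes

Fix shapes $\Lambda,\Lambda'$, and take $V$ with rational coefficients. Define a linear map $\Phi$ from $V\otimes V$ to cycles by

$$\Phi(v_M\otimes v_{M'})=\operatorname{sp}\bigl(X_{(\Lambda\vee\Lambda')/M}\times X_{(\Lambda\wedge\Lambda')/M'}\bigr)-\operatorname{sp}\bigl(X_{\Lambda/M}\times X_{\Lambda'/M'}\bigr).$$

Let $\mathcal C$ be the convex cone of tensors $u$ for which $\Phi(u)$ is effective. Call the multiset union $M\uplus M'$ the *type* of $v_M\otimes v_{M'}$.

Let $f_0$ be the operator on $V$ that inserts a part $1$. For $1\le j<3n$, let $f_j$ replace a part $j$ by $j+1$. Each gives zero when the move is impossible. Put $F_j=f_j\otimes1+1\otimes f_j$.

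**Lemma 8.** *The cone $\mathcal C$ contains $v_\varnothing\otimes v_\varnothing$. It is preserved by projection onto any set of types, and by every $F_j$.*

*Proof.* By Lemma 7, each component of $\operatorname{sp}(X_\Lambda\times X_{\Lambda'})$ contains the fixed point of weight $2\operatorname{wt}\varnothing$. This point is a constant map, so it lies in $\iota(\mathcal X)$, which is open in its closure. Hence this limit cycle is the closure of the fundamental cycle of the normal cone in $TX$. The same holds for the join and meet.

The longest Weyl group element exchanges $B$-stable and $B^-$-stable Schubert varieties, and reverses the order on shapes. Proposition 4 therefore shows that $\Phi(v_\varnothing\otimes v_\varnothing)$ is effective.

The weight $\operatorname{wt}M+\operatorname{wt}M'$ determines the type. By Lemma 7, tensors of different types give cycles with no common component. This proves the assertion about projections.

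Finally, Lemma 7 gives $\partial\Phi(u)=\Phi(\sum_jF_ju)$, so $\sum_jF_j$ preserves $\mathcal C$. If $u$ has a single type, the nonzero $F_ju$ have distinct types. Projecting before and after applying $\sum_jF_j$ shows that each $F_j$ preserves $\mathcal C$. ∎

The next construction is modelled on the usual encoding of a pair of row and column sets by one Plücker coordinate.

**Lemma 9.** *Let $w=\sum v_M$, summed over all $M\subset\{1,\dots,3n\}$ that contain exactly one of $j$ and $2n+1-j$ for each $1\le j\le n$. Then $w\otimes w\in\mathcal C$.*

*Proof.* Call $v\in V$ *good* if $v\otimes v\in\mathcal C$. The vector $v_\varnothing$ is good. By Lemma 8, the following operations preserve goodness:

1. Applying $1+f_j$, because $(1+f_j)\otimes(1+f_j)=1+F_j+\frac12F_j^2$.
2. Deleting all terms that contain $j$, or deleting all terms that do not contain $j$.
3. Swapping the positions $j$ and $j+1$, provided that $j+1$ is absent from every term or $j$ is present in every term.

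For the third operation, apply $1+f_j$ and then delete terms. In the first case delete those containing $j$, and in the second case those not containing $j+1$.

Let $I=\{1,\dots,n\}\cup\{2n+1,\dots,3n\}$. Start from $v_\varnothing$. For each $k\in I$ in decreasing order, apply $1+f_0$ and move the content of position $1$ to position $k$ by swaps. This gives $\sum_{M\subset I}v_M$. Then delete the terms that do not contain all of $1,\dots,n$.

Now perform the following step for $j=1,\dots,n$. At its start, positions $j,\dots,n$ are occupied in every term, and positions $n+1,\dots,2n+1-j$ are empty in every term. Apply $1+f_n$. By swaps, move the content of position $n+1$ to position $2n+1-j$, and the content of position $n$ to position $j$.

The result of these $n$ steps is $w$. ∎

For a strict partition $\kappa$ with parts at most $n$ and length $\ell(\kappa)$, define the $n$-element set

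$$\widehat\kappa=\{2n+1-j:1\le j\le n,\ j\notin\kappa\}\cup\{2n+1,\dots,2n+\ell(\kappa)\}.$$

For $1\le i\le n$ we have

$$c_{2n+1-i}(\widehat\kappa)=i+c_{i+1}(\kappa),\qquad c_{2n+i}(\widehat\kappa)=\max\bigl(c_1(\kappa)-i+1,\,0\bigr).$$

Hence $\kappa\mapsto\widehat\kappa$ preserves joins and meets.

Take $\Lambda=\lambda\sqcup\widehat\mu$ and $\Lambda'=\nu\sqcup\widehat\rho$. For $k\le n$ we have $c_k(\Lambda)=n+c_k(\lambda)$, and similarly for $\Lambda'$. Therefore

$$\Lambda\vee\Lambda'=(\lambda\vee\nu)\sqcup\widehat{\mu\vee\rho},\qquad\Lambda\wedge\Lambda'=(\lambda\wedge\nu)\sqcup\widehat{\mu\wedge\rho}.$$

Let $u$ be the projection of $w\otimes w$ onto the types whose parts greater than $n$ form the multiset

$$\widehat\mu\uplus\widehat\rho=\widehat{\mu\vee\rho}\uplus\widehat{\mu\wedge\rho}.$$

By Lemmas 8 and 9, $\Phi(u)$ is effective.

Suppose a term $v_M\otimes v_{M'}$ of $u$ satisfies $M\le\Lambda$ and $M'\le\Lambda'$. For $k>n$ we have $c_k(M)+c_k(M')=c_k(\Lambda)+c_k(\Lambda')$, so equality holds in each summand. Thus the parts greater than $n$ of $M$ and $M'$ are $\widehat\mu$ and $\widehat\rho$ respectively. The definition of $w$ then forces $M=\mu\sqcup\widehat\mu$ and $M'=\rho\sqcup\widehat\rho$. This term occurs in $u$ with coefficient $1$. The same argument applies to $\Lambda\vee\Lambda'$ and $\Lambda\wedge\Lambda'$.

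Write $X[\lambda/\mu]$ for $X_{(\lambda\sqcup\widehat\mu)/(\mu\sqcup\widehat\mu)}$. We have shown that

$$\Phi(u)=\operatorname{sp}\bigl(X[(\lambda\vee\nu)/(\mu\vee\rho)]\times X[(\lambda\wedge\nu)/(\mu\wedge\rho)]\bigr)-\operatorname{sp}\bigl(X[\lambda/\mu]\times X[\nu/\rho]\bigr)$$

is effective.

The shifted diagram $(\lambda\sqcup\widehat\mu)/(\mu\sqcup\widehat\mu)$ is $\lambda/\mu$ translated $n$ steps along the main diagonal, so it has the same Q-function. By (8), the coefficient of $Q_\tau$ in the difference in Theorem C equals $\int_{\Phi(u)}P_\tau(\mathcal S^\vee)$, which is nonnegative. ∎
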